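\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sy}{\mathbb{S}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\esup}{ess\,sup}

\begin{document}

\title[Shear-thickening fluids driven by measures]{Steady flows of shear-thickening fluids\\ driven by measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the existence of steady three-dimensional flows of power-law fluids,
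\[
\dv(u\otimes u)-\dv(|Du|^{p-2}Du)+\nabla P=\mu,\qquad \dv u=0,
\]
driven by a finite measure $\mu$ of arbitrary size, in the whole range $2<p\le 3$. The flow is either periodic, or it adheres to the wall of a container and $\mu$ is supported inside. The velocity gradient lies in the optimal Marcinkiewicz space $L^{3(p-1)/2,\infty}$. Earlier results reached such forces only for $p$ close to $3$.

For the system without convective term and $2\le p\le3$ we also obtain Calder\'on--Zygmund estimates in an explicit range below the duality exponent, and the pointwise bound of the velocity by the Wolff potential of $\mu$. The proofs rest on the Schwarz lemma in a strip and on a numerical bound for the $L^{12}$ norm of the projection onto incompressible strains.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the system
\begin{equation}\label{eq:NS}
\begin{aligned}
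\dv(u\otimes u)-\dv A(x,Du)+\nabla P&=\mu-\dv f&&\text{in }\Omega,\\
\dv u&=0&&\text{in }\Omega,\\
u&=0&&\text{on }\partial\Omega.
\end{aligned}
\end{equation}
Here $\Omega$ is a bounded Lipschitz domain in $\R^3$, or a cubic torus $\T$, in which case the last line is replaced by $\int_\T u=0$. The unknowns are the velocity $u$ and the pressure $P$, and $Du$ is the symmetric part of $\nabla u$. The model for the stress $A$ is the power law
\[
J(Z):=|Z|^{p-2}Z .
\]
The force consists of a finite $\R^3$-valued measure $\mu$ and a harmless part given by $f\in L^{p'}$. We also study the Stokes system
\begin{equation}\label{eq:St}
-\dv A(x,Du)+\nabla P=-\dv F,\qquad \dv u=0 .
\end{equation}

If $p>3$, measures belong to the dual of the energy space $W^{1,p}$, and \eqref{eq:NS} is solved by the classical theory \cite{Lad69,Lio69}. If $p\le3$, a single point force already produces infinite energy. A measure is the divergence of a field $F\in L^{3/2,\infty}$, so one needs estimates for the stress at the exponent $3/2$ instead of $p'$. This gap is fixed by the problem and is not small. The question we answer is therefore
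\begin{center}
\emph{Does every shear-thickening power-law fluid admit a steady flow\\ when the force is a measure?}
\end{center}
Theorem~\ref{thm:exist} gives a positive answer for all periodic forces with zero mean, and for all forces supported inside a container.

\subsection{Context and related results}
For scalar equations of $p$-Laplace type, solvability with measure data is due to Boccardo and Gallou\"et \cite{BG89}, and the pointwise estimate by Wolff potentials to Kilpel\"ainen and Mal\'y \cite{KM94}. These results were extended to the $p$-Laplace system by Dolzmann, Hungerb\"uhler and M\"uller \cite{DHM97} and by Kuusi and Mingione \cite{KuMi18}. All these works test the equation with bounded nonlinear functions of the solution. For fluids this fails twice. Such test functions are not solenoidal, and their symmetric gradients have no sign when paired with $J(Du)$.

The methods that do survive are perturbative. Iwaniec \cite{Iwa92}, Iwaniec and Sbordone \cite{IS94} and Lewis \cite{Lew93} obtained estimates for exponents close to the natural one. Some restriction is necessary, since Colombo and Tione \cite{CT} constructed $p$-harmonic functions of infinite energy in $W^{1,p-1+\varepsilon}$. Existence below duality was obtained by means of weighted spaces by Bul\'{\i}\v{c}ek, Diening and Schwarzacher \cite{BDS16}. Bul\'{\i}\v{c}ek, Burczak and Schwarzacher \cite{BBS16} carried this over to \eqref{eq:St} for all $F\in L^s$, $s>1$, when $p=2$ and $A$ is asymptotically linear.

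The closest earlier result is that of M\^{\i}ndril\u{a} and Schwarzacher \cite{MS21}. They solve \eqref{eq:St} for $p>1$, and the system with convective term for $p>2$, for general stresses of $p$-growth and data $F\in L^s$ with $s\ge p'-\varepsilon_0$. Here $\varepsilon_0>0$ is small and not explicit, so measures are covered only if $p'-\varepsilon_0<3/2$. Potential estimates for \eqref{eq:St} are known for solutions of finite energy and data in divergence form \cite{MZZ}. Explicit norms of Fourier multipliers were recently used in \cite{ISSV} to prove second order estimates for the symmetric $p$-Laplacian with $p$ near $2$. To our knowledge, neither existence nor a priori estimates for measure data were known throughout $2<p<3$, even without the convective term.

We use the analytic family of powers of a field, by which Iwaniec and Sbordone \cite{IS94} proved the stability of the Hodge decomposition; see also Rochberg and Weiss \cite{RW83}. In those works one moves a short distance in the complex parameter. Two observations allow us to move a definite distance. First, the projection $\Pi$ onto incompressible strains is orthogonal. Hence the relevant holomorphic function is even and is bounded by $1$ on the central line of its strip. Secondly, $\Pi$ is, up to a multiple of the identity, an average of planar second order Riesz transforms. This variant of the method of rotations of Iwaniec and Martin \cite{IM96} gives $\|\Pi\|_{L^{12}\to L^{12}}\le 65$, which is just enough to pass the exponent $3/2$.

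Three further ideas are adapted from earlier work. Nonlinear limits are identified on an exhausting family of sets on which the duality pairing is restored, as in \cite{BDS16,BBS16}. The convective term is handled by subtracting a flow that carries the singularity, as in \cite{MS21}; our auxiliary flow also carries its own self-interaction. The potential estimate is derived by comparison with force-free flows, as in \cite{KuMi18}.

\emph{Paper structure:} The rest of this section contains the assumptions and the results. Section~\ref{S2} collects notation and known facts. Sections~\ref{S3} and~\ref{S4} contain the two main tools, the bound for $\Pi$ and a nonlinear inequality derived from it. Section~\ref{S5} treats the Stokes system, and Section~\ref{S6} proves the existence theorem.

\subsection{Assumptions}
Throughout, $2\le p\le3$ and
\begin{equation}\label{eq:exp}
q:=\tfrac32(p-1),\qquad s_0:=\tfrac{100}{67}<\tfrac32,\qquad t_0:=s_0(p-1)<q\le p .
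\end{equation}
We write $\Sy$ for the five-dimensional space of symmetric trace-free $3\times3$ matrices with the Frobenius product. The norm of $L^r$ is $\|\cdot\|_r$, and $\|g\|_{r,\infty}:=\sup_{\lambda>0}\lambda|\{|g|>\lambda\}|^{1/r}$.

\begin{assumption}\label{ass:A}
The mapping $A(x,\cdot):\Sy\to\Sy$ is measurable in $x$ and continuous in its second argument. There are $c_0,c_1,\nu>0$ such that
\begin{gather}
|A(x,Z)|\le c_1(1+|Z|^{p-1}),\label{eq:growth}\\
(A(x,Z_1)-A(x,Z_2)):(Z_1-Z_2)\ge c_0|Z_1-Z_2|^p,\label{eq:mon}\\
\lim_{|Z|\to\infty}\esup_x\frac{|A(x,Z)-\nu J(Z)|}{|Z|^{p-1}}=0.\label{eq:asym}
\end{gather}
\end{assumption}

This covers the power law, Ladyzhenskaya's law $\nu_0Z+\nu J(Z)$ and the Carreau law $\nu(1+|Z|^2)^{(p-2)/2}Z$. Outside the set of points $x$ where $A$ is given we put $A=\nu J$. Assumption~\ref{ass:A} is in force in all that follows, and constants may depend on $p$ and $A$ without further mention.

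\subsection{Weak and very weak solutions}
A solenoidal field $u\in W^{1,p-1}_0(\Omega)\cap L^2(\Omega)$, with zero mean if $\Omega=\T$, is a \emph{very weak solution} of \eqref{eq:NS} if
\[
\int_\Omega\big(A(x,Du)-u\otimes u-f\big):\nabla\varphi\dd x=\int_\Omega\varphi\cdot\mathrm{d}\mu
\]
for all solenoidal $\varphi\in C_c^\infty(\Omega;\R^3)$. Very weak solutions of \eqref{eq:St} in an open set are defined in the same way, without a boundary condition and without the requirement $u\in L^2$. We speak of a \emph{weak solution} if $\nabla u\in L^p$.

\subsection{Results}

\begin{theorem}\label{thm:exist}
Let $2<p\le3$ and $f\in L^{p'}(\Omega)$, and let $\mu$ be a finite $\R^3$-valued measure. Assume one of the following:
\begin{enumerate}
\item[(i)] $\Omega$ is a bounded Lipschitz domain and $\mu$ is supported in a compact set $K\subset\Omega$;
\item[(ii)] $\Omega=\T$ and $\mu(\T)=0$.
\end{enumerate}
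Then \eqref{eq:NS} has a very weak solution with
\begin{equation}\label{eq:main}
\|\nabla u\|_{L^{q,\infty}(\Omega)}+\|P\|_{L^{3/2,\infty}(\Omega)}\le C.
\end{equation}
The constant depends only on $\Omega$, $K$ and upper bounds for $|\mu|(\Omega)$ and $\|f\|_{p'}$. The solution is a limit of weak solutions with mollified $\mu$. The same holds if the convective term is omitted.
\end{theorem}

The estimates behind this theorem are local, and they hold for all very weak solutions in $W^{1,t_0}$, whether or not these arise by approximation.

\begin{theorem}\label{thm:local}
Let $2\le p\le 3$ and $s_0\le s\le p'$, and let $\Oc'\Subset\Oc$ be bounded open sets. If $u\in W^{1,t_0}(\Oc)$ is a very weak solution of \eqref{eq:St} with $F\in L^s(\Oc)$, then
\begin{equation}\label{eq:local}
\|\nabla u\|_{L^{s(p-1)}(\Oc')}^{p-1}\le C\Big(1+\|F\|_{L^s(\Oc)}+\|u\|_{W^{1,t_0}(\Oc)}^{p-1}\Big)
\end{equation}
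with $C=C(s,\Oc,\Oc')$. If $s>s_0$, the same is true with $L^s$ and $L^{s(p-1)}$ replaced by $L^{s,\infty}$ and $L^{s(p-1),\infty}$.
\end{theorem}

In particular such a solution has locally finite energy if $F\in L^{p'}$. Our last result is the Kilpel\"ainen--Mal\'y estimate for fluids.

\begin{theorem}\label{thm:wolff}
Let $2\le p\le3$, let $\mu$ be an $\R^3$-valued Radon measure on an open set $\Oc\subset\R^3$, and let $u\in W^{1,t_0}_{\mathrm{loc}}(\Oc)$ be a very weak solution of
\begin{equation}\label{eq:pSt}
-\dv J(Du)+\nabla P=\mu,\qquad \dv u=0 .
\end{equation}
If $B_R(x)\subset\Oc$ and
\[
\mathbf W(x,R):=\int_0^R\Big(\frac{|\mu|(B_r(x))}{r^{3-p}}\Big)^{\frac1{p-1}}\frac{\mathrm{d}r}{r}<\infty,
\]
then $x$ is a Lebesgue point of $u$ and
\[
|u(x)|\le C(p)\Big(\fint_{B_R(x)}|u|\dd y+\mathbf W(x,R)\Big).
\]
\end{theorem}

Thus near a point force at the origin, $|u(x)|\le C|x|^{-(3-p)/(p-1)}$ if $p<3$.

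\begin{rem}
The space $L^{q,\infty}$ in \eqref{eq:main} cannot be replaced by $L^q$. Otherwise a Dirac mass would act boundedly on solenoidal fields in $W^{1,3}$, and such fields need not be bounded.

We do not treat measures of infinite energy that accumulate at a no-slip wall; our method would need a numerical bound for the half-space analogue of $\Pi$. We make no claim about uniqueness, about $p<2$, or about \eqref{eq:NS} for $p=2$.
\end{rem}

\section{Definitions and auxiliary results}\label{S2}

\subsection{The projection onto incompressible strains}
Bounded subsets of $\R^3$ are regarded as subsets of a sufficiently large torus $\T$. Let $\Hc$ be the Helmholtz projection onto solenoidal fields on $\T$, and let $\Delta^{-1}$ annihilate constants. We put
\[
\Kc:=2D\Delta^{-1}\Hc,\qquad \Pi G:=\Kc\dv G\quad\text{for }G:\T\to\Sy .
\]
The operator $\Kc$ has order $-1$ and annihilates gradients. The operator $\Pi$ is a Fourier multiplier. Its symbol vanishes at $\xi=0$, and for $\xi\ne0$ and $n=\xi/|\xi|$ it is
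\begin{equation}\label{eq:symbol}
\Pi_nZ=Zn\otimes n+n\otimes Zn-2(Zn\cdot n)\,n\otimes n .
\end{equation}
This is the orthogonal projection of $\Sy$ onto $\{a\otimes n+n\otimes a:a\perp n\}$. Hence $\Pi$ is an orthogonal projection in $L^2$, and $\Pi Dv=Dv$ for every periodic solenoidal $v$. We let $\Pi$ act on complex-valued fields as well, and we extend the product $Z:Z'$ bilinearly. Since the symbol is real, symmetric and even,
\begin{equation}\label{eq:symm}
\int_\T\Pi G:G'\dd x=\int_\T G:\Pi G'\dd x .
\end{equation}

Multipliers that are smooth and homogeneous of degree zero are bounded on $L^r(\T)$ and on $L^{r,\infty}(\T)$ for $1<r<\infty$. This applies to $\Pi$, to $\Kc\dv$, to $\nabla^2\Delta^{-1}$, and to the map $Dv\mapsto\nabla v$ (Korn's inequality).

\subsection{Known results}
We use four facts from the literature.

\emph{Riesz transforms.} The multiplier $(\xi_1^2-\xi_2^2)/(\xi_1^2+\xi_2^2)$ has norm at most $r-1$ on $L^r(\R^2)$ for $2\le r<\infty$; see \cite{NV04,BM03}.

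\emph{Pressure.} Let $\Oc$ be a bounded Lipschitz domain or $\T$. There is a linear map $\Sigma\mapsto P$, bounded on $L^r(\Oc)$ for all $1<r<\infty$, with the following property. If $\int\Sigma:\nabla\varphi=0$ for all solenoidal test functions, then $\dv(\Sigma-PI)=0$. See \cite[Chapter III]{Gal11}.

\emph{Measures as divergences.} For a finite measure $\mu$ on $\R^3$ let $F_\mu:=\nabla\big(\frac1{4\pi|\cdot|}*\mu\big)$. Then
\begin{equation}\label{eq:Fmu}
-\dv F_\mu=\mu,\qquad |F_\mu(x)|\le C\int\frac{\mathrm{d}|\mu|(y)}{|x-y|^2},\qquad \|F_\mu\|_{3/2,\infty}\le C|\mu|(\R^3).
\end{equation}
The same holds on $\T$ for $F_\mu:=-\nabla\Delta^{-1}\mu$, provided $\mu(\T)=0$.

\emph{Force-free flows.} If $h\in W^{1,p}(B_{1/2})$ solves \eqref{eq:pSt} with $\mu=0$, then $|Dh|^{(p-2)/2}Dh\in W^{1,2}(B_{1/4})$, with a bound depending only on $\|h\|_{W^{1,p}(B_{1/2})}$; see \cite{DK13}. By the inequalities of Sobolev and Korn,
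\begin{equation}\label{eq:DK}
\|\nabla h\|_{L^{3p}(B_{1/4})}\le C\big(\|h\|_{W^{1,p}(B_{1/2})}\big).
\end{equation}

\subsection{Localisation}
We write $a\odot b$ for the symmetric part of $a\otimes b$.

\begin{lemma}\label{lem:loc}
Let $B\subset\T$ be a ball and let $u\in W^{1,t_0}(B)$ solve \eqref{eq:St} with $F\in L^{s_0}(B)$. There is a matrix field $\sigma$ with $\|\sigma\|_{L^{s_0}(B)}\le C\|A(\cdot,Du)-F\|_{L^{s_0}(B)}$ such that, for every Lipschitz function $\eta$ with compact support in $B$,
\begin{align}
(I-\Pi)(\eta Du)&=(I-\Pi)\big(\nabla^2\Delta^{-1}(u\cdot\nabla\eta)-u\odot\nabla\eta\big),\label{eq:loc1}\\
\Pi\big(\eta A(\cdot,Du)\big)&=\Kc\dv(\eta F)+\Kc(\sigma\nabla\eta).\label{eq:loc2}
\end{align}
\end{lemma}

\begin{proof}
We have $\eta Du=D(\eta u)-u\odot\nabla\eta$ and $\eta u=\Hc(\eta u)+\nabla\Delta^{-1}(u\cdot\nabla\eta)$. Since $I-\Pi$ annihilates $D\Hc(\eta u)$, this gives \eqref{eq:loc1}. Let $P$ be the pressure in $B$ and $\sigma:=A(\cdot,Du)-F-PI$. Then $\dv\sigma=0$, so
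\[
\dv\big(\eta A(\cdot,Du)\big)=\dv(\eta F)+\nabla(\eta P)+\sigma\nabla\eta .
\]
Applying $\Kc$ gives \eqref{eq:loc2}.
\end{proof}

\section{An explicit bound for the projection}\label{S3}

The aim of this section is the following estimate. The value of the constant matters.

\begin{theorem}\label{thm:Pi}
For $2\le r<\infty$ and complex-valued fields,
\[
\|\Pi\|_{L^r\to L^r}\le\tfrac45+2\sqrt{42/5}\,(r-1).
\]
In particular, with $\ell:=5/12$,
\begin{equation}\label{eq:65}
\|\Pi\|_{L^r\to L^r}\le65^{|1/r-1/2|/\ell}\qquad\text{whenever }|1/r-1/2|\le\ell .
\end{equation}
\end{theorem}

\subsection{Averaging over rotations}
Let $R\in SO(3)$ have columns $a,b,e$. The matrices
\begin{gather*}
T_0=\frac{3e\otimes e-I}{\sqrt6},\qquad T_1=\sqrt2\,e\odot a,\qquad T_2=\sqrt2\,e\odot b,\\
T_3=\frac{a\otimes a-b\otimes b}{\sqrt2},\qquad T_4=\sqrt2\,a\odot b
\end{gather*}
form an orthonormal basis of $\Sy$. We define a symmetric operator on $\Sy$ and a scalar symbol by
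\begin{gather*}
Y_R:=3\,(T_1\otimes T_1-T_2\otimes T_2)+2\sqrt3\,(T_0\otimes T_3+T_3\otimes T_0),\\
m_R(\xi):=\frac{(\xi\cdot a)^2-(\xi\cdot b)^2}{(\xi\cdot a)^2+(\xi\cdot b)^2},
\end{gather*}
with $m_R=0$ on the line $\R e$. Note that $\tr Y_R=0$ and $\tr Y_R^2=18+24=42$. Below, $\mathrm{d}R$ is the Haar probability measure.

\begin{lemma}\label{lem:rot}
For every unit vector $n$,
\[
\Pi_n=\tfrac25I-2\int_{SO(3)}m_R(n)\,Y_R\dd R .
\]
\end{lemma}

\begin{proof}
Given a unit vector $e\ne\pm n$, choose the frame $(a,b,e)$ for which $n=\alpha a+\gamma e$ with $\alpha>0$, and call the corresponding operator $Y^e$. Turning this frame about $e$ by an angle $\phi$ fixes $T_0$, turns $(T_1,T_2)$ by $\phi$, and turns $(T_3,T_4)$ by $2\phi$. For the turned frame we thus have $m_R(n)=\cos2\phi$ and $Y_R=\cos2\phi\,Y^e+\sin2\phi\,\widetilde Y^e$, with $\widetilde Y^e$ independent of $\phi$. Averaging over $\phi$ gives
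\[
\overline Y:=2\int_{SO(3)} m_R(n)Y_R\dd R=\fint_{S^2}Y^e\dd e .
\]
The operator $\overline Y$ is symmetric and commutes with the rotations about $n$. Under these rotations $\Sy$ splits into three inequivalent irreducible subspaces: the line through $N:=(3n\otimes n-I)/\sqrt6$, the range of $\Pi_n$, and the remaining plane. Hence $\overline Y$ acts on them as scalars $y_0,y_1,y_2$, and $y_0+2y_1+2y_2=0$.

In the frame defining $Y^e$,
\[
T_0n=\frac{2\gamma e-\alpha a}{\sqrt6},\quad T_1n=\frac{\alpha e+\gamma a}{\sqrt2},\quad T_2n=\frac{\gamma b}{\sqrt2},\quad T_3n=\frac{\alpha a}{\sqrt2}.
\]
For $T,T'\in\Sy$ we have $T:N=\sqrt{3/2}\;Tn\cdot n$ and, by \eqref{eq:symbol},
\[
\Pi_nT:T'=2\,Tn\cdot T'n-\tfrac43(T:N)(T':N).
\]
It follows that
\begin{align*}
Y^eN:N&=\tfrac32\big(6\alpha^2\gamma^2+2\alpha^2(2\gamma^2-\alpha^2)\big)=15\alpha^2\gamma^2-3\alpha^4,\\
\tr(\Pi_nY^e)&=2\big(\tfrac32\alpha^2-2\alpha^2\big)-\tfrac43\,Y^eN:N=-\alpha^2-\tfrac43\,Y^eN:N .
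\end{align*}
As $e$ ranges over the sphere, $\gamma$ is uniformly distributed in $[-1,1]$. So the means of $\alpha^2$, $\alpha^2\gamma^2$ and $\alpha^4$ are $\frac23$, $\frac2{15}$ and $\frac8{15}$. Therefore $y_0=2-\frac85=\frac25$ and $2y_1=-\frac23-\frac8{15}=-\frac65$, and then $y_2=\frac25$. This says that $\frac25I-\overline Y=\Pi_n$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:Pi}}
By Fubini's theorem and a rotation, $m_R$ is a multiplier of norm at most $r-1$ on $L^r(\R^3)$. It has mean zero on balls centred at the origin, and for almost every $R$ it is continuous at all other points of the dual lattice of $\T$. By transference \cite[Theorem 4.3.7]{Gra14}, the periodic multiplier $\mathcal M_R$ with this symbol obeys the same bound. It maps real functions to real functions. By the Marcinkiewicz--Zygmund theorem \cite[Theorem 5.5.1]{Gra14}, the bound therefore persists for functions with values in a Hilbert space.

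The action of $SO(3)$ on the complexification of $\Sy$ is irreducible, so Schur's lemma gives $\int Y_R^2\dd R=\frac{42}5I$. Since $r'\le2$, Jensen's inequality yields, for every field $G'$,
\[
\int\|Y_RG'\|_{r'}\dd R\le\Big(\int_\T\Big(\int|Y_RG'(x)|^2\dd R\Big)^{r'/2}\mathrm{d}x\Big)^{1/r'}=\sqrt{42/5}\,\|G'\|_{r'} .
\]
For trigonometric polynomials $G,G'$, Lemma~\ref{lem:rot} gives
\[
\int_\T\Pi G:G'=\frac25\int_\T\Big(G-\fint_\T G\Big):G'-2\int_{SO(3)}\int_\T\mathcal M_RG:Y_RG'\dd x\dd R .
\]
H\"older's inequality now proves the first assertion. For $r=12$ the bound is less than $0.8+5.8\cdot11<65$, and for $r=2$ the norm is $1$. The Riesz--Thorin theorem and duality give \eqref{eq:65}.\qed

\section{A nonlinear inequality below duality}\label{S4}

No differential equation appears in this section. Let $\delta\in(0,1)$ be the absolute constant fixed after Lemma~\ref{lem:hol}. We call a pair of fields $G,\Sigma:\T\to\Sy$ \emph{aligned} if
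\begin{equation}\label{eq:aligned}
|\Sigma-J(G)|\le\delta|G|^{p-1}\quad\text{almost everywhere}.
\end{equation}
Its \emph{residual} is the function
\[
\Rc(G,\Sigma):=|G-\Pi G|+|\Pi\Sigma|^{\frac1{p-1}} .
\]
The residual vanishes if $G$ is an incompressible strain and $\Sigma$ is balanced by a pressure. We show that it controls the pair.

\begin{theorem}\label{thm:key}
Let $(G,\Sigma)$ be aligned, with $G\in L^{t_0}(\T)$. Then for every $t\in[t_0,p]$,
\[
\|G\|_t\le C\|\Rc(G,\Sigma)\|_t,\qquad \|G\|_{t,\infty}\le C\|\Rc(G,\Sigma)\|_{t,\infty},
\]
where $C=C(p)$. The left-hand sides are not assumed to be finite.
\end{theorem}

\subsection{Even holomorphic functions in a strip}
Recall that $\ell=5/12$, and note that $1/s_0-1/2=0.17$.

\begin{lemma}\label{lem:hol}
There is $\delta_1\in(0,1)$ with the following property. Let $\psi$ be even and holomorphic in $\{|\operatorname{Re}z|<\ell\}$, with $|\psi(z)|\le65^{|\operatorname{Re}z|/\ell}$. Then
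\[
|\psi(x_0)|+|\psi(x_1)-1|\ge\delta_1\qquad\text{for all real }x_0,x_1\text{ with }|x_1|\le x_0\le0.17 .
\]
\end{lemma}

\begin{proof}
Suppose not. By Montel's theorem and evenness there is an admissible $\psi$ with $\psi(x_0)=0$ and $\psi(x_1)=1$, where $0\le x_1<x_0\le0.17$. Put
\[
\beta:=\frac{\pi}{2\ell}=\frac{6\pi}5,\qquad b(z):=\frac{\sin\beta(x_0-z)}{\sin\beta(x_0+z)} .
\]
In the strip $0\le\operatorname{Re}z\le\ell$ the function $b$ is holomorphic, and its only zero is the simple zero $x_0$. Moreover $|b|=1$ on both edges, and $|b|\to1$ as $|\operatorname{Im}z|\to\infty$. The maximum principle applied to $65^{-z/\ell}\psi(z)/b(z)$ gives
\[
|\psi(x)|\le g(x):=65^{x/\ell}\,b(x)\qquad\text{for }0\le x<x_0 .
\]
The cotangent is convex on $(0,\pi/2)$, and $2\beta x_0<\pi/2$. Hence
\[
(\log g)'(x)=\frac{\log65}{\ell}-\beta\big(\cot\beta(x_0-x)+\cot\beta(x_0+x)\big)\le\frac{\log65-\pi\cot\beta x_0}{\ell}.
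\]
Now $\beta x_0\le0.204\,\pi<0.641<\arctan\frac34$, so that
\[
\pi\cot\beta x_0>\tfrac43\pi>4.18>\log65 .
\]
Since $g(0)=1$, there is $\kappa>0$ with $|\psi(x)|\le e^{-\kappa x}$ on $[0,x_0)$. This excludes $x_1>0$. If $x_1=0$, it contradicts $\psi(0)=1$ and $\psi'(0)=0$.
\end{proof}

We fix $\delta:=\delta_1/130$ in \eqref{eq:aligned}.

\begin{lemma}\label{lem:layer}
Let $(G,\Sigma)$ be aligned, and suppose that $|G|$ is bounded above and away from zero on $\{G\ne0\}$. Then $\|G\|_t\le C(p)\|\Rc(G,\Sigma)\|_t$ for all $t\in[t_0,p]$.
\end{lemma}

\begin{proof}
By homogeneity we may assume $\|G\|_t=1$. Let $s:=t/(p-1)\in[s_0,p']$ and
\[
G_z:=|G|^{t(\frac12+z)-1}G,\qquad \psi(z):=\int_\T\Pi G_z:G_{-z}\dd x,
\]
with $G_z=0$ where $G=0$. The function $\psi$ is entire, and it is even by \eqref{eq:symm}. If $|\operatorname{Re}z|\le\ell$ and $1/r=1/2+\operatorname{Re}z$, then $\|G_z\|_r=\|G_{-z}\|_{r'}=1$. By \eqref{eq:65}, $\psi$ therefore satisfies the hypotheses of Lemma~\ref{lem:hol}.

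Take $x_0:=1/s-1/2\le0.17$ and $x_1:=1/t-1/2$. We have $x_1\le x_0$ because $p\ge2$, and $-x_1\le x_0$ because $1/s+1/t=p'/s\ge1$. Moreover $G_{x_1}=G$, $G_{x_0}=J(G)$ and $\int G_z:G_{-z}=1$. Consequently
\[
|\psi(x_1)-1|\le\|G-\Pi G\|_t,\qquad |\psi(x_0)|\le\|\Pi J(G)\|_s\le\|\Pi\Sigma\|_s+65\delta .
\]
Lemma~\ref{lem:hol} gives $\|\Rc(G,\Sigma)\|_t+\|\Rc(G,\Sigma)\|_t^{p-1}\ge\delta_1/2$, which is the claim.
\end{proof}

\subsection{Level sets}
Put $t_-:=\frac54(p-1)$, so that $p-1<t_-<t_0$; also $p<4$. To an aligned pair with $G\in L^{t_0}$ we attach the nonincreasing functions
\begin{equation}\label{eq:Md}
M(\lambda):=\int_\T\min\Big\{\Big(\frac{|G|}\lambda\Big)^{t_-},\Big(\frac{|G|}\lambda\Big)^{4}\Big\}\dd x,\qquad d(\lambda):=|\{\Rc(G,\Sigma)>\lambda\}| .
\end{equation}
Clearly
\begin{equation}\label{eq:Mbounds}
|\{|G|>\lambda\}|\le M(\lambda)\le\lambda^{-t_0}\|G\|_{t_0}^{t_0}.
\end{equation}

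\begin{lemma}\label{lem:levels}
There is $C_1=C_1(p)\ge1$ such that, for all $t\in[t_0,p]$ and $0<a<b<\infty$,
\begin{equation}\label{eq:levels}
\int_a^b\lambda^{t}M(\lambda)\frac{\mathrm{d}\lambda}\lambda\le C_1\Big(a^tM(a)+b^tM(b)+\int_a^b\lambda^td(\lambda)\frac{\mathrm{d}\lambda}\lambda\Big).
\end{equation}
\end{lemma}

\begin{proof}
Multiply $(G,\Sigma)$ by the indicator functions of $\{|G|\le a\}$, $\{a<|G|\le b\}$ and $\{|G|>b\}$. This gives aligned pairs $(G^i,\Sigma^i)$, $i=1,2,3$, with residuals $\Rc^i$. Since $1/(p-1)\le1$,
\[
\Rc^2\le\Rc(G,\Sigma)+\Rc^1+\Rc^3 .
\]
The boundedness of $\Pi$ gives $\|\Rc^i\|_r\le C\|G^i\|_r$ for $r=t_-$ and $r=4$. By Chebyshev's inequality,
\[
|\{\Rc^2>3\lambda\}|\le
\begin{cases}
C(a/\lambda)^{t_-}M(a),&\lambda\le a,\\
d(\lambda)+C(a/\lambda)^4M(a)+C(b/\lambda)^{t_-}M(b),&a<\lambda<b,\\
C(b/\lambda)^4M(b),&\lambda\ge b.
\end{cases}
\]
We multiply by $\lambda^{t-1}$ and integrate, using $t_-<t_0\le t\le3$. This bounds $\|\Rc^2\|_t^t$ by the right-hand side of \eqref{eq:levels}. By Lemma~\ref{lem:layer} the same is true of $\|G^2\|_t^t$.

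Finally, let $M^2$ be defined as in \eqref{eq:Md} with $G^2$ in place of $G$. Then
\[
M(\lambda)\le(a/\lambda)^4M(a)+M^2(\lambda)+(b/\lambda)^{t_-}M(b)
\]
and $\int_0^\infty\lambda^{t-1}M^2(\lambda)\dd\lambda\le C\|G^2\|_t^t$. Integration over $(a,b)$ proves \eqref{eq:levels}.
\end{proof}

The next lemma is stated for abstract functions, because we shall also apply it to limits.

\begin{lemma}\label{lem:absorb}
Let $M,d:(0,\infty)\to[0,\infty)$ be nonincreasing and satisfy \eqref{eq:levels} for all $t\in[t_0,p]$ and $0<a<b<\infty$. Suppose that $d$ and $\lambda^{t_0}M(\lambda)$ are bounded. Put $\varepsilon:=1/(2C_1)$ and $\tau_*:=p+\varepsilon/2$. Then for every $\tau\in[t_0,\tau_*]$,
\[
\sup_\lambda\lambda^\tau M(\lambda)\le C\sup_\lambda\lambda^\tau d(\lambda),\qquad
\int_0^\infty\lambda^\tau M(\lambda)\frac{\mathrm{d}\lambda}\lambda\le C\int_0^\infty\lambda^\tau d(\lambda)\frac{\mathrm{d}\lambda}\lambda .
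\]
\end{lemma}

\begin{proof}
Suppose first that $\lambda^tM(\lambda)$ is bounded for some $t\in[t_0,p]$. Fix $\lambda>0$ and introduce the weight $\omega(\kappa):=\min\{\kappa/\lambda,\lambda/\kappa\}^\varepsilon$. Use \eqref{eq:levels} with $a=\lambda e^{-\varrho}$ and $b=\lambda e^\varrho$, multiply by $\varepsilon e^{-\varepsilon\varrho}$, and integrate over $\varrho>0$. The result is
\[
\int_0^\infty\kappa^tM(\kappa)\,\omega\frac{\mathrm{d}\kappa}\kappa\le C_1\varepsilon\int_0^\infty\kappa^tM(\kappa)\,\omega\frac{\mathrm{d}\kappa}\kappa+C_1\int_0^\infty\kappa^td(\kappa)\,\omega\frac{\mathrm{d}\kappa}\kappa .
\]
The first term on the right is finite and can be absorbed. Since $M$ is nonincreasing, the left-hand side is at least $c\lambda^tM(\lambda)$. For $t\le\tau'\le t+\varepsilon/2$ we have $(\lambda/\kappa)^{\tau'-t}\omega\le\omega^{1/2}$, and so
\begin{equation}\label{eq:conv}
\lambda^{\tau'}M(\lambda)\le C\int_0^\infty\kappa^{\tau'}d(\kappa)\min\Big\{\frac\kappa\lambda,\frac\lambda\kappa\Big\}^{\varepsilon/2}\frac{\mathrm{d}\kappa}\kappa .
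\end{equation}

Now assume that the right-hand side of one of the asserted inequalities is finite. As $d$ is bounded and nonincreasing, $\lambda^{\tau'}d(\lambda)$ is then bounded for all $\tau'\in[0,\tau]$. Start from $t=t_0$ and raise the exponent by at most $\varepsilon/2$ at a time. At each step \eqref{eq:conv} shows that $\lambda^{\tau'}M(\lambda)$ is bounded. After finitely many steps we reach \eqref{eq:conv} with $\tau'=\tau$, and both inequalities follow from it.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:key}}
Combine \eqref{eq:Mbounds} with Lemmata~\ref{lem:levels} and~\ref{lem:absorb}.\qed

\section{The Stokes system}\label{S5}

By \eqref{eq:asym} there is $L\ge1$ such that $|\nu^{-1}A(x,Z)-J(Z)|\le\delta|Z|^{p-1}$ for $|Z|>L$. Hence for every solenoidal $u$ and every measurable $0\le\eta\le1$, the pair
\begin{equation}\label{eq:pair}
G:=\eta\,\chi_{\{|Du|>L\}}Du,\qquad \Sigma:=\nu^{-1}\eta^{p-1}\chi_{\{|Du|>L\}}A(\cdot,Du)
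\end{equation}
is aligned. By \eqref{eq:growth},
\begin{equation}\label{eq:bdd}
|G-\eta Du|+|\nu\Sigma-\eta^{p-1}A(\cdot,Du)|\le C .
\end{equation}

\subsection{Proof of Theorem~\ref{thm:local}}
By a covering argument we may assume that $\Oc'$ and $\Oc$ are concentric balls. Let $\eta\in C_c^\infty(\Oc)$ satisfy $0\le\eta\le1$ and $\eta=1$ on $\Oc'$. Put $t:=s(p-1)$, and define $(G,\Sigma)$ by \eqref{eq:pair}. Since
\[
\frac1{t_0}-\frac1p\le\frac1{s_0}-\frac1{p'}\le0.17<\frac13,
\]
we have $W^{1,t_0}\subset L^p$, and $\Kc$ maps $L^{s_0}$ to $L^{p'}$. We use \eqref{eq:loc1} for $\eta$ and \eqref{eq:loc2} for the Lipschitz function $\eta^{p-1}$. Together with \eqref{eq:bdd} they give
\begin{align*}
\|G-\Pi G\|_p&\le C\big(1+\|u\|_{W^{1,t_0}(\Oc)}\big),\\
\|\Pi\Sigma\|_s&\le C\big(1+\|F\|_{L^s(\Oc)}+\|\nabla u\|_{L^{t_0}(\Oc)}^{p-1}\big).
\end{align*}
Theorem~\ref{thm:key} now bounds $\|G\|_t$. Hence it bounds $\|D(\eta u)\|_t$, and Korn's inequality gives \eqref{eq:local}. For $s>s_0$ we have $L^{s,\infty}(\Oc)\subset L^{s_0}(\Oc)$, and the same proof works in the Marcinkiewicz spaces.\qed

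\medskip
If $u\in W^{1,t_0}(\T)$ solves \eqref{eq:St} on the whole torus, then $\Pi Du=Du$ and $\Pi A(\cdot,Du)=\Kc\dv F$. The choice $\eta=1$ in \eqref{eq:pair} then gives an estimate without lower order term:
\begin{equation}\label{eq:periodic}
\|\nabla u\|_{L^{q,\infty}(\T)}^{p-1}\le C\big(1+\|F\|_{L^{3/2,\infty}(\T)}\big).
\end{equation}

\subsection{Identification of nonlinear limits}

\begin{theorem}\label{thm:compact}
Let $u_k\rightharpoonup u$ in $W^{1,t_0}(\Oc)$ and $F_k\to F$ in $L^{s_0}(\Oc)$, where $u_k$ solves \eqref{eq:St} with datum $F_k$. Then $Du_k\to Du$ in $L^1_{\mathrm{loc}}(\Oc)$, and $u$ solves \eqref{eq:St} with datum $F$.
\end{theorem}

\begin{proof}
The second assertion follows from the first by Vitali's theorem. For the first we may pass to subsequences freely. So we assume that $\Oc$ is a ball and that $A(\cdot,Du_k)\rightharpoonup\overline A$ in $L^{s_0}(\Oc)$. Put
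\[
e_k:=Du_k-Du,\qquad a_k:=A(\cdot,Du_k)-\overline A .
\]
Let $E\subset\Oc$ be a compact set on which $Du$ and $\overline A$ are bounded. Such sets exhaust $\Oc$ up to a null set, and $e_k$ is equi-integrable. It is therefore enough to show that $e_k\to0$ in $L^1(E)$. Constants below may depend on $E$ and on the sequence.

\emph{Step 1: the residuals.} Let $\eta\in C_c^\infty(\Oc)$. By Rellich's theorem, the right-hand sides of \eqref{eq:loc1} and \eqref{eq:loc2} for $u_k$ are precompact in $L^{t_0}$ and $L^{s_0}$ respectively. Hence the weakly null sequences $(I-\Pi)(\eta e_k)$ and $\Pi(\eta a_k)$ tend to zero strongly in these spaces. We approximate $\chi_E$ in measure by such functions $0\le\eta\le1$. By H\"older's inequality, $\|(\chi_E-\eta)e_k\|_{t_-}$ and $\|(\chi_E-\eta)a_k\|_{5/4}$ are then small uniformly in $k$. Thus
\begin{equation}\label{eq:res0}
\|(I-\Pi)(\chi_Ee_k)\|_{t_-}+\|\Pi(\chi_Ea_k)\|_{5/4}\to0 .
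\end{equation}

\emph{Step 2: the oscillations have finite energy on $E$.} Define $(G_k,\Sigma_k)$ by \eqref{eq:pair} with $u_k$ and $\eta=\chi_E$, and let $M_k,d_k$ be as in \eqref{eq:Md}. By Helly's theorem we may assume $M_k\to M$ and $d_k\to d$ pointwise. The limits satisfy \eqref{eq:levels}, and $\lambda^{t_0}M(\lambda)$ is bounded by \eqref{eq:Mbounds}.

The fields $G_k-\chi_Ee_k$ and $\nu\Sigma_k-\chi_Ea_k$ are uniformly bounded. By \eqref{eq:res0}, $\Rc(G_k,\Sigma_k)$ is therefore dominated by the sum of a sequence tending to zero in measure and a sequence bounded in $L^4$. Hence $d(\lambda)\le C\min\{1,\lambda^{-4}\}$. Since $p<\tau_*<4$, Lemma~\ref{lem:absorb} gives
\begin{equation}\label{eq:Mlimit}
M(\lambda)\le C\lambda^{-\tau_*}.
\end{equation}

\emph{Step 3: the duality pairing.} For $\lambda>L$ let $\chi_k$ be the indicator function of $E\cap\{|Du_k|\le\lambda\}$. Write
\[
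e_k':=\chi_ke_k,\quad e_k'':=(\chi_E-\chi_k)e_k,\quad a_k':=\chi_ka_k,\quad a_k'':=(\chi_E-\chi_k)a_k .
\]
On $E$ we have $|e_k|\le C(1+|G_k|)$ and $|a_k|\le C(1+|G_k|)^{p-1}$. Moreover $\int_{\{|G_k|>\lambda\}}|G_k|^{t_-}\le\lambda^{t_-}M_k(\lambda)$. So \eqref{eq:Mlimit} gives
\begin{equation}\label{eq:high}
\limsup_k\|e_k''\|_{t_-}\le C\lambda^{1-\tau_*/t_-},\qquad \limsup_k\|a_k''\|_{5/4}\le C\lambda^{p-1-4\tau_*/5}.
\end{equation}
Next, $\int\chi_k|G_k|^p\le C+p\int_1^\lambda\kappa^{p-1}M_k(\kappa)\dd\kappa$. As $\tau_*>p$, the upper limit of this quantity is bounded independently of $\lambda$. Since $(p-1)t_-'\ge p$ and $5\ge p$, we obtain
\begin{equation}\label{eq:low}
\limsup_k\|a_k'\|_{t_-'}\le C\lambda^{p-1-p/t_-'},\qquad \limsup_k\|e_k'\|_5\le C\lambda^{1-p/5}.
\end{equation}
By \eqref{eq:symm},
\[
\int a_k':e_k'=\int a_k':(I-\Pi)(\chi_Ee_k-e_k'')+\int\Pi(\chi_Ea_k-a_k''):e_k' .
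\]
Using \eqref{eq:res0}, \eqref{eq:high} and \eqref{eq:low}, we find
\begin{equation}\label{eq:pairing}
\limsup_k\Big|\int a_k':e_k'\Big|\le C\big(\lambda^{(p-\tau_*)/t_-}+\lambda^{4(p-\tau_*)/5}\big).
\end{equation}

\emph{Step 4: monotonicity.} By \eqref{eq:mon},
\[
c_0\int|e_k'|^p\le\int a_k':e_k'+\int_E\big(\overline A-A(\cdot,Du)\big):(e_k-e_k'') .
\]
The field $\overline A-A(\cdot,Du)$ is bounded on $E$, and $e_k\rightharpoonup0$. By \eqref{eq:high} and \eqref{eq:pairing}, the upper limits of $\|e_k'\|_p$ and $\|e_k''\|_{t_-}$ therefore tend to zero as $\lambda\to\infty$. Since $\chi_Ee_k=e_k'+e_k''$, the proof is complete.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:wolff}}
For $B_r(y)\Subset\Oc$ put
\[
\Phi(y,r):=r\Big(\fint_{B_r(y)}|\nabla u|^{t_0}\Big)^{1/t_0},\qquad \mathsf m(y,r):=\Big(\frac{|\mu|(B_r(y))}{r^{3-p}}\Big)^{\frac1{p-1}} .
\]

\begin{lemma}\label{lem:decay}
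There is $\theta\in(0,\frac14)$, and for each $\epsilon>0$ there is $C_\epsilon$, depending otherwise only on $p$, such that
\begin{align}
\Phi(y,\theta r)&\le\tfrac12\Phi(y,r)+C\,\mathsf m(y,r),\label{eq:decay}\\
\Phi(y,r/2)&\le\epsilon\,\Phi(y,r)+C_\epsilon\Big(\fint_{B_r(y)}|u|+\mathsf m(y,r)\Big).\label{eq:cacc}
\end{align}
\end{lemma}

\begin{proof}
The class of solutions of \eqref{eq:pSt} and both inequalities are invariant under $u\mapsto c\,u(y+r\,\cdot)$. So we take $y=0$, $r=1$ and $\Phi(0,1)=1$.

Let $u_k$ be solutions that are bounded in $W^{1,t_0}(B_1)$ and whose data satisfy $|\mu_k|(B_1)\to0$. Extend $\mu_k$ by zero outside $B_1$. By \eqref{eq:Fmu}, $F_{\mu_k}\to0$ in $L^{3/2,\infty}$. Theorem~\ref{thm:local} bounds $\nabla u_k$ in $L^{q,\infty}_{\mathrm{loc}}(B_1)$, and $q>t_0$. By Theorem~\ref{thm:compact} and Korn's inequality, a subsequence converges strongly in $W^{1,t_0}_{\mathrm{loc}}(B_1)$ to a solution $h$ with zero force.

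If \eqref{eq:cacc} failed for some $\epsilon$, we would find such a sequence with $u_k\to0$ in $L^1(B_1)$ and $\Phi_{u_k}(0,\frac12)>\epsilon$. Then $h=0$, which contradicts the strong convergence.

For \eqref{eq:decay}, consider any force-free solution $h$ with zero mean in $B_1$ and $\Phi_h(0,1)\le1$. Theorem~\ref{thm:local} with $s=p'$ bounds $h$ in $W^{1,p}(B_{1/2})$. By \eqref{eq:DK} and H\"older's inequality, $\Phi_h(0,\theta)\le C(p)\theta^{1-1/p}$. Fix $\theta$ so that this is at most $\frac14$. If \eqref{eq:decay} failed for every $C$, we would find solutions $u_k$ with zero mean, $\Phi_{u_k}(0,1)=1$, $|\mu_k|(B_1)\to0$ and $\Phi_{u_k}(0,\theta)>\frac12$. Their limit would satisfy $\Phi_h(0,\theta)\ge\frac12$, a contradiction.
\end{proof}

By scaling we may assume $x=0$ and $R=2$. The number
\[
S:=\sup\{r^3\Phi(y,r):B_{2r}(y)\subset B_1\}
\]
is finite, because $\nabla u\in L^{t_0}(B_1)$ and $4>3/t_0$. Cover a ball $B_r(y)$ occurring in this supremum by a bounded number of balls $B_{r/4}(z)$ with $z\in B_r(y)$. Then $B_r(z)\subset B_1$, and we apply \eqref{eq:cacc} to $B_{r/2}(z)$. Since $(3-p)/(p-1)\le3$, this gives
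\[
S\le C\epsilon S+CC_\epsilon\big(\|u\|_{L^1(B_1)}+\mathsf m(0,1)\big).
\]
Choosing $\epsilon$ small, we obtain $\Phi(0,\frac12)\le C\|u\|_{L^1(B_1)}+C\,\mathbf W(0,2)$.

Let $r_j:=\theta^j/2$. Summing \eqref{eq:decay}, and using $\mathsf m(0,r_j)\le C\int_{r_j}^{2r_j}\mathsf m(0,r)\,\mathrm{d}r/r$, we get
\[
\sum_{j\ge0}\Phi(0,r_j)\le2\Phi(0,\tfrac12)+C\,\mathbf W(0,2).
\]
By Poincar\'e's inequality, the mean oscillation of $u$ on $B_{r_j}$ is at most $C\Phi(0,r_j)$. Hence the means of $u$ over $B_{r_j}$ converge, the origin is a Lebesgue point, and the asserted bound holds.\qed

\section{Proof of Theorem~\ref{thm:exist}}\label{S6}

Now $p>2$, and so $q>3/2$. Fix $m>3$ with $1/m>1/q-1/3$. Fields with zero mean or zero trace whose gradients are bounded in $L^{q,\infty}$ then form a precompact subset of $L^m$. We treat case (i), with $\overline\Omega\subset\T$, and indicate the changes for the other cases at the end.

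\subsection{Approximate problems}
Let $\mu_k$ be mollifications of $\mu$. After enlarging $K$ we may assume that they are supported in $K$, and $\|\mu_k\|_1\le|\mu|(\Omega)$. Since $p>9/5$, problem \eqref{eq:NS} with $\mu_k$ in place of $\mu$ has a weak solution $u_k\in W^{1,p}_0(\Omega)$; see \cite{Lio69}. Put $F_k:=\chi_\Omega F_{\mu_k}$. Each $F_k$ is bounded. By \eqref{eq:Fmu}, the sequence is bounded in $L^{3/2,\infty}(\T)$, and it is uniformly bounded outside any neighbourhood of $K$.

In what follows, $C$ depends only on the quantities listed in the theorem. In particular it does not depend on $k$.

\subsection{A flow that carries the singularity}
We first record that quadratic data are subcritical.

\begin{lemma}\label{lem:boot}
Let $w\in W^{1,t_0}(\Oc)\cap L^m(\Oc)$ solve \eqref{eq:St} with $|F|\le|w|^2+\Gamma$, where $\Gamma$ is a constant, and let $\Oc'\Subset\Oc$. Then $\|w\|_{W^{1,p}(\Oc')}+\|w\|_{L^6(\Oc')}$ is bounded in terms of $\Oc$, $\Oc'$, $\Gamma$, $\|w\|_{W^{1,t_0}(\Oc)}$ and $\|w\|_{L^m(\Oc)}$.
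\end{lemma}

\begin{proof}
Suppose that $w$ is controlled in $L^r_{\mathrm{loc}}$ for some $r>3$. If $r\ge2p'$, we apply Theorem~\ref{thm:local} with $s=p'$ and then Sobolev's inequality. Otherwise we apply it with $s=r/2\in(\frac32,p')$. This controls $\nabla w$ in $L^{r/2}_{\mathrm{loc}}$, and hence $w$ in $L^{\tilde r}_{\mathrm{loc}}$, where $\frac13-\frac1{\tilde r}=2(\frac13-\frac1r)$. Starting from $r=m$, we reach the first case after finitely many steps.
\end{proof}

\begin{lemma}\label{lem:aux}
For every $k$ there are a solenoidal field $U_k\in W^{1,p}_0(\Omega)$ and $N_k\in L^{p'}(\Omega)$ with
\[
\|\nabla U_k\|_{q,\infty}+\|U_k\|_m+\|N_k\|_{p'}\le C,
\]
such that for all solenoidal $\varphi\in W^{1,p}_0(\Omega)$,
\begin{equation}\label{eq:aux}
\int_\Omega\big(A(x,DU_k)-U_k\otimes U_k-F_k-N_k\big):\nabla\varphi\dd x=0 .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: a periodic problem.} Let $\Lambda\ge1$ and $j>2\Lambda$ be chosen below. Take a continuous $\vartheta:[0,\infty)\to[0,1]$ that equals $1$ on $[2\Lambda,j]$ and vanishes outside $[\Lambda,2j]$, and put $\Theta(v):=\vartheta(|v|)\,v\otimes v$. For $v\in L^m(\T)$ let $\mathcal Tv\in W^{1,p}(\T)$ be the weak solution with zero mean of \eqref{eq:St} on $\T$ with the bounded datum $F_k+\Theta(v)$. It exists and is unique by monotone operator theory. By \eqref{eq:mon}, the map $\mathcal T:L^m\to L^m$ is continuous.

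If $\|\Theta(v)\|_{3/2}\le1$, then \eqref{eq:periodic} gives
\begin{equation}\label{eq:w}
\|\nabla\mathcal Tv\|_{q,\infty}+\|\mathcal Tv\|_m\le C_2,
\end{equation}
with $C_2$ independent of $k$, $\Lambda$ and $j$. On the other hand,
\[
\int_\T|\Theta(v)|^{3/2}\le\int_{\{|v|\ge\Lambda\}}|v|^3\le\Lambda^{3-m}\|v\|_m^m .
\]
Fix $\Lambda$ with $\Lambda^{3-m}C_2^m\le1$. Then $\mathcal T$ maps the closed ball of radius $C_2$ in $L^m$ into a precompact subset of itself. Schauder's theorem provides a fixed point $w$, and it satisfies \eqref{eq:w}.

By Lemma~\ref{lem:boot}, $\|w\|_{L^6(\T)}$ is bounded by a constant that depends on $\|F_k\|_\infty$ but not on $j$. We have
\[
|w\otimes w-\Theta(w)|\le4\Lambda^2+|w|^2\chi_{\{|w|>j\}}
\]
and $2p'<6$. So we can choose $j=j(k)$ so large that
\begin{equation}\label{eq:Theta}
\|w\otimes w-\Theta(w)\|_{p'}\le C .
\end{equation}

\emph{Step 2: the boundary condition.} Fix an open set $\mathcal V$ with $K\subset\mathcal V\Subset\Omega$, and $\zeta\in C_c^\infty(\Omega)$ with $\zeta=1$ on $\mathcal V$. The $F_k$ are uniformly bounded in a neighbourhood of $\T\setminus\mathcal V$. Hence Lemma~\ref{lem:boot} and \eqref{eq:w} give
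\begin{equation}\label{eq:away}
\|\nabla w\|_{L^p(\T\setminus\mathcal V)}+\|w\|_{L^6(\T\setminus\mathcal V)}\le C .
\end{equation}
Write $w=\curl\Psi$ with $\Psi:=-\curl\Delta^{-1}w$, so that $\|\Psi\|_{W^{1,m}}\le C$. Set
\[
U_k:=\curl(\zeta\Psi)=\zeta w+\nabla\zeta\times\Psi .
\]
This field is solenoidal, has compact support in $\Omega$, and equals $w$ on $\mathcal V$. Since $m>3\ge p\ge q$, it satisfies the bounds \eqref{eq:w} and \eqref{eq:away} with larger constants. Finally, \eqref{eq:aux} holds with
\[
N_k:=A(\cdot,DU_k)-A(\cdot,Dw)+\big(w\otimes w-U_k\otimes U_k\big)+\big(\Theta(w)-w\otimes w\big).
\]
The first two differences vanish on $\mathcal V$, so $\|N_k\|_{p'}\le C$ by \eqref{eq:Theta} and \eqref{eq:away}.
\end{proof}

\subsection{Uniform estimates}
Put $v:=u_k-U_k$. We subtract \eqref{eq:aux} from the equation for $u_k$ and test with $v$. We have $u_k\otimes u_k-U_k\otimes U_k=v\otimes u_k+U_k\otimes v$ and $\int v\otimes u_k:\nabla v=0$. By \eqref{eq:mon} and Korn's inequality,
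\begin{align*}
c\|\nabla v\|_p^p&\le\|U_k\|_3\|v\|_6\|\nabla v\|_2+\big(\|f\|_{p'}+\|N_k\|_{p'}\big)\|\nabla v\|_p\\
&\le C\|\nabla v\|_p^2+C\|\nabla v\|_p .
\end{align*}
Since $p>2$, this gives $\|\nabla v\|_p\le C$. As $q\le p$, we conclude that
\begin{equation}\label{eq:uniform}
\|\nabla u_k\|_{L^{q,\infty}(\Omega)}\le C .
\end{equation}

\subsection{Passage to the limit}
By \eqref{eq:uniform}, a subsequence converges weakly in $W^{1,t_0}_0(\Omega)$ and strongly in $L^m(\Omega)$ to a solenoidal field $u$, and $\|\nabla u\|_{q,\infty}\le C$. Each $u_k$ solves \eqref{eq:St} in $\Omega$ with the datum $F_k+f+u_k\otimes u_k$. Since $s_0<3/2$, the mollifications $F_{\mu_k}$ converge to $F_\mu$ in $L^{s_0}(\Omega)$. Hence the data converge in $L^{s_0}(\Omega)$ to $F_\mu+f+u\otimes u$. By Theorem~\ref{thm:compact}, $u$ is a very weak solution of \eqref{eq:NS}.

The field $A(\cdot,Du)-u\otimes u-f-F_\mu$ is bounded by $C$ in $L^{3/2,\infty}(\Omega)$. By interpolation, the pressure map of Section~\ref{S2} is bounded on this space. This proves \eqref{eq:main}.

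\subsection{The remaining cases}
In case (ii) we use the periodic $F_k:=F_{\mu_k}$. We omit Step 2 in the proof of Lemma~\ref{lem:aux} and take $U_k:=w$ and $N_k:=\Theta(w)-w\otimes w$. The rest is unchanged. If the convective term is absent, we take $\Theta=0$ and drop all quadratic terms. The proof of Theorem~\ref{thm:exist} is complete.\qed

\end{document}
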